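\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist{nolistsep,noitemsep}

\newcommand{\eps}{\varepsilon}
\newcommand{\avgdeg}{\overline{\Delta}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tm}{\widetilde m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\out}{out}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{locallemma}{The Lov\'asz Local Lemma}
\newtheorem*{mcdiarmid}{McDiarmid's Inequality}

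\title{Colourings and transversals up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the vertices of a graph are partitioned so that the average degree in each part is at most $d$ and no vertex has more than $\mu\ge1$ neighbours in any one part. We prove that parts of size $d+C\mu$ guarantee an independent transversal, where $C$ is an absolute constant. Up to the value of $C$, this is best possible for all $1\le\mu\le d$.

This sharpens a theorem of Kang and Kelly and of Glock and Sudakov, which asks for parts of size $d+o(d)$ when $\mu=o(d)$. The case $\mu=1$ shows that Reed's list colouring conjecture (1999), although false as stated, holds up to an additive constant.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ and $H$ be finite graphs. We say that $H$ is a \emph{cover graph for $G$ via $L$} if the \emph{lists} $L(v)$, $v\in V(G)$, partition $V(H)$ into independent sets, and every edge of $H$ joins the lists of two adjacent vertices of $G$. The vertices of $H$ are called \emph{colours}. An \emph{independent transversal} is an independent set of $H$ with one colour from each list. As in~\cite{KK}, the \emph{maximum average colour degree} and the \emph{maximum colour multiplicity} are
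\[
\avgdeg_L(H)=\max_{v}\frac1{|L(v)|}\sum_{c\in L(v)}\deg_H(c)
\quad\text{and}\quad
\mu_L(H)=\max_{c,v}|N_H(c)\cap L(v)|.
\]
The latter is also known as the local degree. Our subject is the following question.
\begin{enumerate}[(A)]
\item What is the least $\Lambda'=\Lambda'(d,\mu)$ such that lists of size at least $\Lambda'$ guarantee an independent transversal whenever $\avgdeg_L(H)\le d$ and $\mu_L(H)\le\mu$?
\end{enumerate}
We write $\Lambda(d,\mu)$ for the answer under the stronger hypothesis $\Delta(H)\le d$.

Without a bound on the multiplicity, both problems are understood. For maximum degree the answer is $2d$, by results of Haxell~\cite{Hax} and Szab\'o and Tardos~\cite{ST}. For average degree, $4d$ suffices~\cite{DEKO,WW}, and Groenland, Kaiser, Treffers and Wales~\cite{GKTW} showed that the constant $4$ is optimal.

Interest in small multiplicity comes from list colouring. Given a list-assignment of $G$, join $(v,i)$ to $(w,i)$ whenever $vw$ is an edge and $i$ lies in both lists. The result is a cover graph of multiplicity at most $1$, whose independent transversals are the proper list colourings. Let $\Lambda_\ell(d)\le\Lambda(d,1)$ be the threshold for covers of this kind with maximum degree at most $d$. Reed~\cite{Reed} conjectured that $\Lambda_\ell(d)=d+1$. Bohman and Holzman~\cite{BH} showed that $\Lambda_\ell(d)\ge d+2$ for $d\ge2$, while Reed and Sudakov~\cite{RS} proved that $\Lambda_\ell(d)=d+o(d)$. Loh and Sudakov~\cite{LS} extended this to $\Lambda(d,\mu)$ for all $\mu=o(d)$. Kang and Kelly~\cite{KK} and, independently, Glock and Sudakov~\cite{GS} then proved that
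\begin{equation}\label{eq:KK}
\Lambda'(d,\mu)=d+o(d)\quad\text{whenever }\mu=o(d).
\end{equation}
Later work includes new constructions by Haxell and Wdowinski~\cite{HW} and a packing version of the Loh--Sudakov theorem by Zhang~\cite{Zhang}. To our knowledge, it has remained open even whether $\Lambda_\ell(d)-d$ is bounded.

\subsection*{The additive error term}

We determine the order of the error term in~\eqref{eq:KK} over the whole range of $\mu$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $d\ge0$ and $\mu\ge1$. If $H$ is a cover graph for $G$ via $L$ with
\begin{itemize}
\item $\avgdeg_L(H)\le d$,
\item $\mu_L(H)\le\mu$, and
\item $|L(v)|\ge d+C\mu$ for all $v\in V(G)$,
\end{itemize}
then $H$ has an independent transversal.
\end{theorem}

A lower bound of the same order follows from the construction method of~\cite{HW}.

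\begin{proposition}\label{prop:lower}
For all integers $1\le\mu\le d$ we have $\Lambda(d,\mu)\ge d+\mu$. If $\mu$ divides $d$ and $d\ge2\mu^2$, then $\Lambda(d,\mu)\ge d+2\mu$.
\end{proposition}

Thus $\Lambda(d,\mu)$ and $\Lambda'(d,\mu)$ are both $d+\Theta(\mu)$, uniformly for $1\le\mu\le d$. The applications of~\eqref{eq:KK} discussed in~\cite{KK} improve accordingly. We refer to that paper for the definitions in (ii).

\begin{corollary}\label{cor}
For an absolute integer constant $C$, the following hold.
\begin{enumerate}[(i)]
\item $d+2\le\Lambda_\ell(d)\le\Lambda(d,1)\le d+C$ for all integers $d\ge2$.
\item A multigraph of maximum degree $\Delta$ has adaptable choosability at most $\lceil\sqrt\Delta\rceil+C$. If its edge multiplicities are at most $\mu$, then its single-conflict chromatic number is at most $\lceil\sqrt\Delta\rceil+C\mu$.
\item A multipartite graph with at most $k^2-Ck$ parts of size $k$, and at most one edge between any two parts, has an independent transversal.
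\end{enumerate}
\end{corollary}

Indeed, lists of size $k$ give average colour degree at most $\Delta/k$ in (ii), and at most $k-C$ in (iii). Part (ii) sharpens the bound $(1+o(1))\sqrt\Delta$ of Molloy and Thron~\cite{MT}. Part (iii) concerns a problem of Erd\H{o}s, Gy\'arf\'as and {\L}uczak~\cite{EGL}, for which~\eqref{eq:KK} gives $k^2-o(k^2)$.

\subsection*{Structure of the paper}

Section~\ref{sec:tools} develops our probabilistic tools. In Section~\ref{sec:outline} we state the results of the two phases of the proof and deduce Theorem~\ref{thm:main}. The phases are carried out in Sections~\ref{sec:main} and~\ref{sec:finish}. We close with some open problems. Proposition~\ref{prop:lower} is proved in the appendix.

\section{Probabilistic tools}\label{sec:tools}

All index sets are finite. For a vector $x$ and a matrix $P$, we write $x(S)=\sum_{i\in S}x_i$ and $P(S,S')=\sum_{u\in S,v\in S'}P(u,v)$, and $P_u$ denotes a row of $P$. Inequalities between vectors are coordinatewise, and $z^+=\max\{z,0\}$. A function of variables $(\omega_i)_{i\in I}$ is \emph{$a$-Lipschitz} if changing $\omega_i$ alone changes its value by at most $a(i)$. A function of a subset of $I$ is regarded as a function of the indicator variables.

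We use two standard results; see~\cite{AS,McD}.

\begin{locallemma}
Consider events $A$, each determined by a nonempty set $I_A$ of independent random variables, and let $0<\tau\le1/2$. If
$\sum_{A:\,i\in I_A}\Prob[A]e^{2\tau|I_A|}\le\tau$
for every variable $i$, then with positive probability none of the events occurs.
\end{locallemma}

This is the usual asymmetric form with the weights $\Prob[A]e^{2\tau|I_A|}$, since $1-z\ge e^{-2z}$ for $0\le z\le5/8$.

\begin{mcdiarmid}
If $f$ is an $a$-Lipschitz function of independent random variables, then $\Prob[|f-\E f|>\lambda]\le2\exp(-2\lambda^2/\sum_ia(i)^2)$.
\end{mcdiarmid}

\subsection*{Rounding without logarithmic losses}

We must control many functions at once, with errors that do not depend on how many there are. The stratification in the next proof follows Harvey's treatment of linear functions~\cite{Har}.

\begin{lemma}\label{lem:simul}
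The following holds for all sufficiently large $k$. For each $j$, let $f_j$ be an $a_j$-Lipschitz function of independent random variables $(\omega_i)_{i\in I}$, where $a_j\le1/k$, and let $m_j\ge\max\{1,a_j(I)\}$. If $\sum_ja_j(i)^{20m_j}\le1$ for every $i$, then some outcome satisfies $|f_j-\E f_j|\le k^{-1/5}m_j$ for all $j$.
\end{lemma}

\begin{proof}
For $n\in\{k/2,k,2k,\dots\}$, let $I_{j,n}=\{i:a_j(i)>1/(2n)\}$, and let $f_{j,n}$ be the expectation of $f_j$ given the variables in $I_{j,n}$. Then $f_{j,k/2}=\E f_j$, and we stop at the first $n$ with $I_{j,n}=\supp a_j$, where $f_{j,n}=f_j$. For $n\ge k$ with $N=|I_{j,n}|\ge1$, let $A_{j,n}$ be the event that
\[
|f_{j,n}-f_{j,n/2}|>(k^{-1/4}N+m_j\sqrt n)/n.
\]
Condition on the variables in $I_{j,n/2}$. The others have Lipschitz constants at most $1/n$, so McDiarmid's Inequality gives
$\Prob[A_{j,n}]\le2\exp(-2k^{-1/2}N-4m_jn^{1/4})$.
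With $\tau=k^{-1/2}$ and $i\in I_{j,n}$, we obtain
\[
\Prob[A_{j,n}]e^{2\tau N}\le(2n)^{-20m_j}/n\le a_j(i)^{20m_j}/n.
\]
The sum over $j$ and $n$ is at most $2/k\le\tau$. By the Local Lemma, some outcome avoids all the events. For this outcome,
\[
|f_j-\E f_j|\le k^{-1/4}\sum_{n\ge k}\frac{|I_{j,n}|}{n}+\sum_{n\ge k}\frac{m_j}{\sqrt n}
\le4k^{-1/4}a_j(I)+4k^{-1/2}m_j\le k^{-1/5}m_j.\qedhere
\]
\end{proof}

Next comes a weighted form of the random halving method of Alon~\cite{Alon}. Let $\Gamma$ be a graph on $I$. For $x\in[0,1]^I$, put $\Delta(x)=\max_{i\in\supp x}x(N_\Gamma(i))$. Call $x$ \emph{$k$-coarse} if its nonzero values are all at least $1/k$. A \emph{$k$-thinning} of a $2k$-coarse vector is obtained by replacing each value in $(0,1/k)$ by $0$ or $1/k$.

\begin{lemma}\label{lem:thin}
Let $k$ be sufficiently large, let $1\le D\le k$, and let $x$ be $2k$-coarse with $\Delta(x)\le D$. For each $j$, let $F_j$ be a multilinear function and let $b_j\in[0,1]^I$. Suppose that $|\partial_iF_j(z)|\le b_j(i)$ for all $i\in\supp x$ and all $z\in[0,1]^I$ with $z\le2x$. Let $m_j\ge\max\{1,\ip{b_j}x\}$, and suppose that
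\[
\sum_j(b_j(i)/k)^{20m_j}\le1\quad\text{for all }i\in\supp x.
\]
Then some $k$-thinning $x'$ of $x$ satisfies $\Delta(x')\le\Delta(x)+2k^{-1/5}D$ and $|F_j(x')-F_j(x)|\le2k^{-1/5}m_j$ for all $j$.
\end{lemma}

\begin{proof}
Thin the coordinates independently so that $\E x'=x$. Then $x'\le2x$ and $\E F_j(x')=F_j(x)$. The Lipschitz constants $b_j(i)/k$, $i\in\supp x$, sum to at most $2m_j$. Apply Lemma~\ref{lem:simul} to the functions $F_j(x')$, with parameter $2m_j$, and to $x'(N_\Gamma(i))$ for $i\in\supp x$, with parameter $2D$. Each variable occurs in at most $2kD$ of the latter, so the sum in that lemma is at most $k^{-20}+2k^2k^{-40}\le1$.
\end{proof}

To \emph{thin down to $k_1$} is to apply Lemma~\ref{lem:thin} for $k=2^lk_1,\dots,2k_1,k_1$ in turn, where $l$ is large enough that the initial vector is $2^{l+1}k_1$-coarse. The factors $2k^{-1/5}$ then sum to at most $16k_1^{-1/5}$. Call a family $(a_j)$ in $[0,1]^I$ \emph{light} if $\sum_ja_j(i)^{20}\le5$ for every $i$. The union of two light families satisfies the displayed condition of Lemma~\ref{lem:thin}.

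\subsection*{Local rules}

A map $\sigma$ that assigns a subset $\sigma(\Omega)\subseteq\Omega$ to each $\Omega\subseteq I$ is \emph{$R$-local} if adding $i$ to $\Omega$ changes $\sigma(\Omega)$ only within distance $R$ of $i$ in $\Gamma[\Omega\cup\{i\}]$. For $p\in[0,1]^I$, let $\Omega_p$ contain each $i$ independently with probability $p_i$.

\begin{lemma}\label{lem:local}
For all $D,R\ge1$ and $\theta>0$ there is $B$ such that the following hold. Let $\sigma$ be $R$-local, let $\Delta(p)\le D$, and put $\Xi=\sigma(\Omega_p)$.
\begin{enumerate}[(a)]
\item If $f$ is $a$-Lipschitz and $g$ is $a'$-Lipschitz, then
\[
|\Cov(f(\Xi),g(\Xi))|\le B\sum a(i_0)\,p_{i_0}\cdots p_{i_r}\,a'(i_r),
\]
where the sum is over the paths $i_0\cdots i_r$ in $\Gamma$ with $0\le r\le2R$. Moreover, $\Var f(\Xi)\le B\|a\|_\infty\ip ap$.
\item If each $f_j$ is $a_j$-Lipschitz and $(a_j)$ is light, then there is $\Omega\subseteq I$ such that
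$f_j(\sigma(\Omega))\le\E f_j(\Xi)+\theta\ip{a_j}p+B$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Omega,\Omega'$ be independent copies of $\Omega_p$. Order $I$, and let $\Omega^i$ agree with $\Omega$ before $i$ and with $\Omega'$ from $i$ onwards. Write $\nabla_if(\Omega)=f(\sigma(\Omega\cup\{i\}))-f(\sigma(\Omega\setminus\{i\}))$. Orthogonality of martingale differences gives
\[
\Cov(f(\Xi),g(\Xi))=\sum_ip_i(1-p_i)\,\E[\nabla_if(\Omega)\nabla_ig(\Omega^i)].
\]
Put $\Omega^*=\Omega\cup\Omega'$, and let $\Ball(i)$ be the ball of radius $R$ about $i$ in $\Gamma[\Omega^*\cup\{i\}]$. This set is independent of the event $i\in\Omega^*$, so the covariance has absolute value at most
\[
\E\sum_{i\in\Omega^*}a(\Ball(i))\,a'(\Ball(i))
\le\sum a(i_0)a'(i_r)\,\E\bigl[\one_{i_0,\dots,i_r\in\Omega^*}|\Ball(i_0)|\bigr],
\]
the last sum being over the same paths as in the statement. A path lies in $\Omega^*$ with probability at most $2^{r+1}p_{i_0}\cdots p_{i_r}$. Every element of $\Ball(i_0)$ is reached from this path by at most $R$ steps outside it. Hence the conditional expectation of $|\Ball(i_0)|$ is at most $(2R+1)\sum_{l\le R}(2D)^l$. This proves the first bound. The second follows by summing over $i_r,\dots,i_1$ and increasing $B$.

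(b) The functions $F_j(x)=\E f_j(\sigma(\Omega_x))$ are multilinear. Put $n_j=\ip{a_j}p+1$ and $M=\sum_{r\le R}(4D)^r$. We thin $p$ down to a large $k_1=k_1(D,R,\theta)$, maintaining $\Delta(x)\le2D$ and $\ip{a_j}x\le2n_j$. At a given step, for $i\in\supp x$ and $z\le2x$ we have
\[
|\partial_iF_j(z)|\le Mb_j(i):=\sum2^rx_{i_1}\cdots x_{i_r}a_j(i_r),
\]
where the sum is over the paths $i=i_0,\dots,i_r$ with $r\le R$. Set $b_j=0$ outside $\supp x$. The coefficients in this sum do not depend on $j$ and total at most $M$, so $(b_j)$ is light by convexity. Reversing the paths shows that $\ip{b_j}x\le\ip{a_j}x$. We may therefore apply Lemma~\ref{lem:thin} to the functions $F_j/M$ and $\ip{a_j}{\cdot}$, with $m_j=2n_j$. For large $k_1$ the two invariants persist, and $F_j$ changes in total by at most $32Mk_1^{-1/5}n_j\le\theta n_j/2$.

For the final vector $x$, the graph $\Gamma[\supp x]$ has maximum degree at most $2Dk_1$. Its balls of radius $R$ thus have size at most some $M'=M'(D,R,k_1)$. Let $M'a_j'(i)$ be the sum of $a_j$ over the ball about $i$. Then $(a_j')$ is light, $a_j'(\supp x)\le a_j(\supp x)\le2k_1n_j$, and $f_j(\sigma(\Omega_x))$ is $M'a_j'$-Lipschitz. Divide these functions by $M'k_2$ and apply Lemma~\ref{lem:simul} with $k=k_2$ and $m_j=1+2k_1n_j/k_2$. We obtain $\Omega$ with
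\[
f_j(\sigma(\Omega))\le F_j(x)+M'k_2+2M'k_1k_2^{-1/5}n_j.
\]
Choose $k_2$ so that the last term is at most $\theta n_j/2$.
\end{proof}

\subsection*{Averaging errors}

Our errors will be too large to absorb one list at a time. The last tool supplies a light family of tests that controls their sums over all sets of lists. For a symmetric nonnegative matrix $P$ on $V$ with row sums at most $1$, define
\begin{equation}\label{eq:s}
g_u=1-P(u,V),\qquad s(A)=|A|-P(A,A)=P(A,V\setminus A)+g(A).
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $\gamma>0$ be sufficiently small, let $P$ be as above with all entries at most $\gamma$, and let $m\in[\gamma,\infty)^V$. There is a finite family $\cB$ of nonnegative vectors on $V$ with the following properties.
\begin{enumerate}[(i)]
\item If $a\in[0,\gamma]^V$ and $a(V)\le1$, then $\ip ba\le1$ for all $b\in\cB$, and $\sum_{b\in\cB}\ip ba^{20}\le5$.
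\item If $\xi\ge0$ and $\ip b\xi\le\ip bm+1$ for all $b\in\cB$, then
$\xi(A)\le8m(A)+\gamma^{2/5}s(A)$ for every $A\subseteq V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu=\gamma^{1/15}$, $\beta=\nu^3$ and $F=\beta\sum_{i\ge0}(1-\beta)^iP^{i+1}$. Like $P$, the matrix $F$ is symmetric, with row sums at most $1$ and entries at most $\gamma$. It satisfies $F-PF=\beta(P-PF)$. Using the Euclidean norm, let $n_u=\|F_u\|^2\le\gamma$ and
\[
\mathcal E_u=\sum_vP(u,v)\|F_u-F_v\|^2+g_u\|F_u\|^2
=(Pn-n)_u+2\ip{F_u}{(F-PF)_u}.
\]
The last term is at most $2\beta\gamma$, and $F(Pn-n)=\beta(PF-P)n\le\beta\gamma$. Hence $F\mathcal E\le3\beta\gamma$. Call $u$ \emph{rough} if $\mathcal E_u>\nu^2\gamma/2$. Every row of $F$ gives the rough vertices total weight at most $6\nu$.

Let $V_1$ consist of the vertices $u$ that are not rough and have $\|F_u\|>\nu\sqrt\gamma$. For $u\in V_1$, the set $Z_u=\{v:\|F_u-F_v\|\le\nu\sqrt\gamma\}$ satisfies $P(u,Z_u)\ge1/2$, so $|Z_u|\ge1/(2\gamma)$. By Cauchy--Schwarz, the rows of the matrix $F^2$ satisfy $\|F^2_u-F^2_v\|_\infty\le\nu\gamma$ for $v\in Z_u$.

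Choose a maximal set $Y\subseteq V_1$ for which the sets $Z_y$ are disjoint. For $y\in Y$, obtain $T_y$ from $F_y^2$ by replacing all entries below $4\nu\gamma$ by zero. Then $T_y\le2F_v^2$ for $v\in Z_y$, and averaging over $Z_y$ gives
\begin{equation}\label{eq:Tsum}
\sum_{y\in Y}T_y\le4\gamma\sum_vF_v^2\le4\gamma.
\end{equation}
For $u\in V_1\setminus Y$, choose $y\in Y$ with $Z_y\cap Z_u\ne\varnothing$ and put $T_u=T_y$; here $\|F_u^2-F_y^2\|_\infty\le2\nu\gamma$. For $u\notin V_1$, put $T_u=0$; if such a $u$ is not rough, then $F_u^2\le\nu\gamma$. Thus $T_u\le2F_u^2$ for all $u$, and $F_u^2-2T_u\le6\nu\gamma$ unless $u$ is rough. The vectors $r_w=\sum_uF(w,u)(F_u^2-2T_u)^+$ therefore satisfy
\begin{equation}\label{eq:rw}
r_w\le12\nu\gamma,\qquad r_w\le F_w^3\le r_w+2\sum_uF(w,u)T_u.
\end{equation}

Let a superscript $0$ indicate that all coordinates $v$ with $m_v>\gamma^{2/3}$ have been set to zero. Let $\cB$ consist of
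\[
T_y^0/\gamma\quad(y\in Y),\qquad r_w^0/\gamma\quad(w\in V),\qquad\gamma^{-2/3}\one_{\{v\}}\quad(v\in V).
\]
For $a$ as in (i), the inner products with these three kinds of vector are at most $1$, $12\nu$ and $\gamma^{1/3}$. By~\eqref{eq:Tsum} and~\eqref{eq:rw}, they sum to at most $4$, $\gamma^{-1}$ and $\gamma^{-2/3}$, respectively. This gives (i).

For (ii), the tests of the third kind give $\xi_v\le m_v+\gamma^{2/3}$. So $\xi-\xi^0\le2(m-m^0)$, and $z=\xi^0-5m^0$ has $\|z\|_\infty\le5\gamma^{2/3}$. The other tests, together with~\eqref{eq:rw} and $T_u\le2F_u^2$, give $F^3z\le3\gamma$. Now $\|(I-P^i)\one_A\|_1\le i\|(I-P)\one_A\|_1\le2i\,s(A)$, and $F^3$ is an average of powers of $P$ with mean exponent $3/\beta$. Therefore
\[
z(A)=\ip{\one_A}{F^3z}+\ip{(I-F^3)\one_A}z\le3\gamma|A|+30\gamma^{7/15}s(A).
\]
As $\gamma|A|\le m(A)$, part (ii) follows.
\end{proof}

\section{A two-phase procedure}\label{sec:outline}

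A random partial colouring perturbs lists and degrees by about $\sqrt{\mu d}$, which can far exceed our slack $C\mu$. A colour that lies in no near-clique of $H$ earns enough extra slack to pay for this. A colour in a clique earns none, but a disjoint union of cliques can be handled exactly by Hall's theorem. We therefore colour at random only to the extent that $H$ differs from a union of cliques, and finish with a matching argument.

Call a cover graph $H$ via $L$ \emph{$\alpha$-matchable} if there are a number $0<\gamma\le\alpha$, a partition $\cK$ of $V(H)$ and weights $x\in[0,1]^{V(H)}$ such that, for all $v$ and all $K\in\cK$,
\begin{enumerate}[(M1)]
\item $x(L(v))=1+\gamma$ and $x(K)\le1$,
\item $x(L(v)\cap K)\le\gamma$, and
\item $x(N_H(c)\setminus K)\le\alpha$ for every $c\in K$.
\end{enumerate}
The first, main phase produces such a cover.

\begin{theorem}\label{thm:phase1}
For every $\alpha>0$ there is $C$ with the following property. Let $\mu\ge1$, and let $H$ be a cover graph for $G$ via $L$ with
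\begin{itemize}
\item $|L(v)|=t$ for all $v\in V(G)$,
\item $\avgdeg_L(H)\le t-C\mu$, and
\item $\mu_L(H)\le\mu$.
\end{itemize}
Then there are $V'\subseteq V(G)$, an independent transversal $\Phi$ of the lists of $V(G)\setminus V'$, and sets $L'(v)\subseteq L(v)\setminus N_H(\Phi)$, $v\in V'$, that induce an $\alpha$-matchable cover.
\end{theorem}

The second phase completes the transversal.

\begin{theorem}\label{thm:phase2}
There is $\alpha>0$ such that every $\alpha$-matchable cover has an independent transversal that meets each $K\in\cK$ at most once.
\end{theorem}

In Theorem~\ref{thm:phase2}, the slack $\gamma$ may be arbitrarily small compared with $\alpha$. For example, take a simple bipartite graph with left degrees $d+1$ and right degrees at most $d$, where $d\ge1/\alpha$. If each edge conflicts with at most $\alpha d$ others, then some conflict-free matching covers the left side. Related results assume a dense graph~\cite{CP} or a polynomially large gap between the degrees~\cite{DP}.

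\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\alpha$ from Theorem~\ref{thm:phase2} and then $C$ from Theorem~\ref{thm:phase1}. In each list, keep the $t=\lceil d+C\mu\rceil$ colours of smallest degree. This increases neither $\avgdeg_L(H)$ nor $\mu_L(H)$. Apply Theorem~\ref{thm:phase1}, and add to $\Phi$ the independent transversal of the lists $L'(v)$ given by Theorem~\ref{thm:phase2}.
\end{proof}

\section{The main phase}\label{sec:main}

In this section we prove Theorem~\ref{thm:phase1}. We may assume $\alpha\le1$. Choose constants
\[
\alpha\gg\kappa\gg\delta\gg\theta\gg u_*\gg h\gg1/C_1\gg1/C,
\]
each sufficiently small in terms of those before it. Put
\[
\rho=\delta^4,\quad\eta=\rho^5,\quad T=\delta^{-1/2},\quad q_*=e^{-3T}/2,\quad R=T/h,
\]
where $h$ is chosen to make $R$ an integer. Let $\gamma=3\mu/t\le3/C$ and $\eps=C_1\gamma$. The constants in $O(\cdot)$ are absolute. Those in $O^*(\cdot)$ may depend on $h$ and the constants before it, but not on $C_1$ or $C$.

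Write $V=V(G)$, let $v_c$ be the vertex whose list contains $c$, and put $y_c=\deg_H(c)/t$. The average of $2-y_c$ over each list is at least $1+\eps$. Delete all colours with $y_c>3$, and keep the notation $H,L,y_c$ for what remains. Then $\Delta(H)\le3t$ and
\begin{equation}\label{eq:start}
\frac1t\sum_{c\in L(v)}(2-y_c)\ge1+\eps+\Bigl(1-\frac{|L(v)|}t\Bigr).
\end{equation}
Our aim is that each colour $c$ should supply slightly more than $(2-y_c)/t$ of its vertex's unit demand.

\subsection*{Dense and sparse colours}

We use a decomposition in the style of Molloy and Reed~\cite{MR}. A \emph{core} is a nonempty set of at most $(1+\delta)t$ colours, each of which has $y_c\le1+\delta$ and at least $(1-\delta)t$ neighbours in the set. Fix a maximal family of disjoint cores. A colour $c$ outside these cores is a \emph{satellite} of one of them, $K^0$, if
\begin{equation}\label{eq:satellite}
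(2-y_c)b\ge1-\kappa,\quad\text{where }b=|N(c)\cap K^0|/t.
\end{equation}
Since $(2-y_c)b=1-(1-b)^2-(y_c-b)b$, this forces $|1-b|\le\sqrt\kappa$ and $y_c-b\le2\kappa$. So a colour is a satellite of at most one core. At most $2\delta(1+\delta)t^2$ edges leave a core, so it has at most $3\delta t$ satellites.

A core together with its satellites is a \emph{cluster}. Every cluster $K$ has $(1-\delta)t\le|K|\le(1+4\delta)t$, and each of its colours has at least $0.9t$ neighbours in $K$. Counting the edges between $K\cap L(v)$ and $K$ gives $|K\cap L(v)|\le2\mu$.

A colour $c$ is \emph{dense} if it lies in a cluster, which we denote by $K_c$. Otherwise it is \emph{sparse}, and we put $K_c=\varnothing$. Define
\[
N^*(c)=N(c)\setminus K_c,\qquad N^+(c)=N(c)\cup K_c,\qquad e_c=|N^*(c)|/t.
\]
The relation $c'\in N^+(c)$ is symmetric, $|N^+(c)|\le3t$, and $|N^+(c)\cap L(v)|\le\gamma t$ for all $v$. For dense $c$, let $n_c=|K_c\setminus(N(c)\cup L(v_c))|/t$. Then
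\begin{equation}\label{eq:dense}
e_c\le2\kappa,\qquad n_c\le2\sqrt\kappa,\qquad y_c\ge|K_c|/t+e_c-n_c-\gamma.
\end{equation}
In a core we have $e_c,n_c\le5\delta$. Hence $e_K=\frac1t\sum_{c\in K}e_c$ and $n_K=\frac1t\sum_{c\in K}n_c$ are both $O(\delta)$.

The following quantities measure the local distance from a union of cliques. Let $m_c=e_c+n_c$ for dense $c$ and $m_c=1$ for sparse $c$. Put
\begin{gather*}
m_v=1-\frac{|L(v)|}t+\frac1t\sum_{c\in L(v)}m_c,\qquad
m_K=\frac1t\sum_{c\in K}(m_c+m_{v_c}),\\
\tm_v=\eps+m_v+\frac1t\sum_{c\in L(v)}m_{K_c}.
\end{gather*}
Thus $m_c,m_v\le1$ and $C_1\gamma\le\tm_v\le4$. At $v$ we shall gain $\eta^2\tm_v$, against an expected error of $O(\theta)\tm_v$.

\subsection*{The random colouring procedure}

For a sparse colour $c$, let $N^s(c)$ be its set of sparse neighbours. Call $c$ \emph{rich} if $y_c>1+\rho$ or $|N^s(c)|<(1-\rho)t$. Its \emph{rate} is $\lambda_c=1-\rho^3$ if it is rich, and $\lambda_c=1$ otherwise. Its \emph{target} is $z_c=\max\{2-y_c,1/10\}+\eta$.

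The procedure has rounds $0,\dots,R$, each with its own \emph{items}.
\begin{itemize}
\item The items of round $0$ are the pairs of nonadjacent colours that lie in the same cluster and in different lists.
\item Round $r\ge1$ has one item $(c,r)$, containing only $c$, for each sparse colour $c$.
\end{itemize}
Two distinct items are adjacent in $\Gamma$ if they contain colours $c$ and $c'$, respectively, with $c'\in N^+(c)\cup L(v_c)$. Given a set $\Omega$ of \emph{activated} items, we \emph{accept} an activated item if it has no activated neighbour in its own round and no accepted neighbour in an earlier round. By induction on the round, this rule is $(R+1)$-local. The colours in accepted items are \emph{used}. They form an independent set with at most one colour in each list.

Let $X_c^r$ and $U_v^r$ indicate that no colour of $N^+(c)$, respectively of $L(v)$, is used in rounds $0,\dots,r$. We activate the items independently, and write
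\[
q_c^r=\E X_c^r,\qquad u_v^r=\E U_v^r,\qquad\pi_c^r=t\,\Prob[c\text{ is used in rounds }0,\dots,r].
\]
The activation probabilities $p_i$ are deterministic and are defined recursively. Each pair has probability $10/t^2$, and
\[
p_{(c,r)}=\begin{cases}
h\lambda_c/(tu_{v_c}^{r-1})&\text{if }u_{v_c}^{r-1}\ge2u_*\text{ and }\pi_c^{r-1}<z_c,\\
0&\text{otherwise.}
\end{cases}
\]
We omit the superscript when $r=R$. A colour is \emph{free} if $X_c=1$. A vertex is \emph{uncoloured} if $U_v=1$, and \emph{saturated} if $u_v<2u_*$.

An item $(c,r)$ can be accepted only if $U_{v_c}^{r-1}=1$. So in each round $r\ge1$, both $\pi_c^r$ and $u_v^r$ change by at most $h$. The pairs containing a dense colour $c$ have total probability $10n_c/t\le20\sqrt\kappa/t$. In particular, an activated pair is accepted with probability at least $0.9$. It follows that
\begin{equation}\label{eq:basic}
\begin{gathered}
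\pi_c\le z_c+h\le3\ \text{ for sparse }c,\qquad 9n_c\le\pi_c\le10n_c\ \text{ for dense }c,\\
u_v\ge u_*,\qquad1-u_v=\frac1t\sum_{c\in L(v)}\pi_c\le10m_v.
\end{gathered}
\end{equation}
The items containing any given colour $c$ have total probability $O^*(m_c/t)$. Thus $\Delta(p)=O^*(1)$, and Lemma~\ref{lem:local} applies.

\begin{claim}\label{cl:decouple}
Let $f\in[0,1]$ be determined by which of the items meeting $N^+(c)\cup N^+(c')$ are accepted. Then $\E[fU_v^r]=u_v^r\,\E f+O^*(\gamma)$ for all $v$ and $r$.
\end{claim}

\begin{proof}
Let $S$ be a set of $O(t)$ colours with $|S\cap L(v)|=O(\gamma t)$. An item meeting both $S$ and $L(v)$ either meets $S\cap L(v)$ or is one of $O(\gamma t^2)$ pairs. Such items therefore have total probability $O^*(\gamma)$. This applies to $S=N^+(c)\cup N^+(c')$. It also applies to $S=\bigcup_{c''\in i}(N^+(c'')\cup L(v_{c''}))$ for any item $i$ that misses $L(v)$.

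Lemma~\ref{lem:local}(a) bounds the covariance by a sum over paths that start at an item meeting $N^+(c)\cup N^+(c')$ and end at an item meeting $L(v)$. Classify the paths by the position of their first item meeting $L(v)$. The sum over that item contributes a factor $O^*(\gamma)$, and the sum over each other item contributes $O^*(1)$.
\end{proof}

\subsection*{The expected gain}

The Caro--Wei argument suggests that a sparse colour can attain $\pi_c\approx1/y_c\ge2-y_c$. The absence of further cores gives a strict gain.

\begin{claim}\label{cl:sparse}
Every sparse colour $c$ has $q_c\ge q_*$. If $v_c$ is not saturated, then $\pi_c\ge z_c$.
\end{claim}

\begin{proof}
Write $y=y_c$, and put
\[
y'=\frac1t\sum_{c'\in N^s(c)}\lambda_{c'}\le y,\qquad
g_r=\frac1t\sum_{c'\in N^s(c)}\lambda_{c'}\Prob[X_c^r=1,\ X_{c'}^r=0].
\]
There are at most $(y-y')t$ dense neighbours of $c$, so $q_c^0\ge1-(y-y')/10\ge0.7$. By Claim~\ref{cl:decouple},
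\[
q_c^r-q_c^{r+1}\le\sum_{c'\in N^s(c)}p_{(c',r+1)}\E[X_c^rX_{c'}^rU_{v_{c'}}^r]
\le h(y'q_c^r-g_r)+O^*(\gamma).
\]
Consequently
\begin{equation}\label{eq:q}
q_c^r\ge q_c^0(1-hy')^r+h\sum_{l<r}g_l(1-hy')^{r-1-l}-O^*(\gamma).
\end{equation}
The first term already gives $q_c\ge q_*$.

Suppose that $v_c$ is not saturated and $\pi_c<z_c$. Then no item $(c,r)$ has probability zero. The neighbours of such an item in its own round have total probability at most $2h/u_*$. So Claim~\ref{cl:decouple} gives
\begin{equation}\label{eq:pi}
\pi_c\ge\lambda_ch\sum_{r<R}q_c^r-2Th/u_*-O^*(\gamma).
\end{equation}
If $y'\le1/4$, then~\eqref{eq:q} and~\eqref{eq:pi} give $\pi_c>2.5>z_c$. Hence $1/4<y'\le3$. Since $e^{-T/4}\ll\rho^6$, the first term of~\eqref{eq:q} gives $\pi_c\ge\lambda_cq_c^0/y'-\rho^6>0.2$. So we must have $z_c=2-y+\eta$. Moreover,
\begin{equation}\label{eq:surplus}
4\ge\frac{q_c^0}{y'}\ge\frac1{y'}-0.4(y-y')\ge2-y+\frac{(1-y')^2}3+0.6(y-y').
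\end{equation}
If $c$ is rich, the last two terms total at least $\rho^2/12$, whereas the factor $\lambda_c$ costs at most $4\rho^3$. If $c$ is not rich but has at least $\rho t$ rich neighbours, then $y-y'\ge\rho^4$. Either case contradicts $\pi_c<z_c$.

So $c$ is not rich and has fewer than $\rho t$ rich neighbours. We assert that
\begin{equation}\label{eq:second}
\sum_{c'\in N^s(c)}|N^s(c')\setminus N(c)|\ge\rho t^2.
\end{equation}
Otherwise, consider the set of all $c'\in N^s(c)$ that are not rich and have $|N^s(c')\setminus N(c)|\le\sqrt\rho\,t$. It omits at most $2\sqrt\rho\,t$ colours of $N^s(c)$, so each of its members has at least $(1-4\sqrt\rho)t$ neighbours in it. It is therefore a core of sparse colours, contrary to maximality.

Let $r\le1/(100h)$. All items of rounds $1,\dots,r$ have probability between $h/(2t)$ and $2h/t$. Fix $c'\in N^s(c)$. For $c''\in N^s(c')\setminus N(c)$ and $1\le l\le r$, consider the event that $(c'',l)$ is the only activated item of rounds $0,\dots,r$ that meets
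\[
N(c)\cup N(c')\cup N(c'')\cup L(v_{c''}).
\]
The items in question have total probability at most $10(0.02+20\sqrt\kappa)\le1/2$, so the event has probability at least $h/(4t)$. These events are disjoint, and each implies $X_c^r=1$ and $X_{c'}^r=0$. By~\eqref{eq:second}, $g_r\ge rh\rho/5$.

The second term of~\eqref{eq:q} is thus at least an absolute positive multiple of $\rho$ whenever $1/2\le rh\le1$. Through~\eqref{eq:pi}, this adds such a multiple of $\rho$ to the bound $\pi_c\ge2-y-\rho^6$ given by~\eqref{eq:surplus}. This again contradicts $\pi_c<z_c$.
\end{proof}

Dense colours make their contribution mainly through a fractional assignment. For a dense colour $c$, let
\[
\omega_c=\frac{1-7n_c-\eta^2(m_c+m_{v_c})}t\in[0.9/t,1/t].
\]
Define the random variables
\[
\Sigma_K=\sum_{c\in K}\omega_c\frac{X_cU_{v_c}}{q_cu_{v_c}},\qquad
W_c=\omega_c\frac{X_c}{q_c}(2-\Sigma_{K_c}),\qquad
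W_v=\sum_{\text{dense }c\in L(v)}W_c.
\]
The factor $2-\Sigma_K$ will keep the load on a cluster at most $1$, because $\Sigma(2-\Sigma)\le1$.

\begin{claim}\label{cl:dense}
If $v$ is not saturated, then $\E W_v\ge u_v+\eta^2\tm_v$.
\end{claim}

\begin{proof}
Some pair in a cluster $K$ is activated with probability at most $5n_K$. By~\eqref{eq:basic}, every $c\in K$ therefore satisfies
\begin{equation}\label{eq:kill}
1-q_c\le3e_c+5n_K\le0.1.
\end{equation}
Fix a dense $c\in L(v)$ and let $K=K_c$. For $c'\in K$, put $\beta_{c'}=\Prob[X_c=X_{c'}=0]$. Since $\E[X_cX_{c'}]\le q_cq_{c'}+\beta_{c'}$, Claim~\ref{cl:decouple} yields
\begin{equation}\label{eq:load}
\frac{\E[X_c\Sigma_K]}{q_c}\le\omega(K)+\frac1t\sum_{c'\in K}\frac{\beta_{c'}}{q_cq_{c'}}+O^*(\gamma).
\end{equation}
We estimate $\beta=\frac1t\sum_{c'\in K}\beta_{c'}$. If $X_c=X_{c'}=0$, then one of the following occurs.

\emph{A pair in $K$ is accepted.} This contributes at most $5.5n_K$ to $\beta$.

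\emph{A colour of $N^*(c)\cap N^*(c')$ is used.} Writing $b_{c''}=|N(c'')\cap K|/t$, the contribution is at most
\[
\frac1t\sum_{c''\in N^*(c)}\pi_{c''}b_{c''}\le\min\{3e_K,\ (1-\kappa/2)e_c\}.
\]
The first bound counts the edges leaving $K$. For the second, note that $\pi_{c''}\le0.2$ if $c''$ is dense or $y_{c''}\ge1.9$. Otherwise $\pi_{c''}\le2-y_{c''}+\eta+h$ and $c''$ fails~\eqref{eq:satellite}, so $\pi_{c''}b_{c''}\le1-\kappa+O(\delta)$.

\emph{Distinct colours $c_1\in N^*(c)$ and $c_2\in N^*(c')$ are used.} This happens within a single round with probability at most $(11+R(h/u_*)^2)e_ce_{c'}\le12e_ce_{c'}$. Next, let $f_r$ indicate that a colour of $N^*(c)$ is used before round $r$, so that $\E f_r\le3e_c$. By Claim~\ref{cl:decouple}, the probability that some $c_2$ is used in a later round than some $c_1$ is at most
\[
\sum_{r=1}^R\ \sum_{\text{sparse }c_2\in N^*(c')}p_{(c_2,r)}\E[f_rU_{v_{c_2}}^{r-1}]\le3Te_ce_{c'}+O^*(\gamma).
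\]
The reverse order is symmetric. Since $Te_K=O(\sqrt\delta)$, this case contributes $O(\sqrt\delta)e_c+O^*(\gamma)$ to $\beta$.

In particular, $\beta=O(\sqrt\delta)$. We also have $\beta_{c'}\le1-q_c$ and $\frac1t\sum_{c'\in K}(1-q_{c'})=O(\delta)$. With~\eqref{eq:kill}, these give
\[
\frac1t\sum_{c'\in K}\frac{\beta_{c'}}{q_cq_{c'}}\le\beta+O(\sqrt\delta)(1-q_c)\le6n_K+(1-\kappa/3)e_c+O^*(\gamma).
\]
As $\omega(K)=|K|/t-7n_K-\eta^2m_K$, it follows from~\eqref{eq:load} that
\[
\E W_c\ge\omega_c\bigl(2-|K|/t+\eta^2m_K-(1-\kappa/3)e_c-O^*(\gamma)\bigr).
\]
The expression in brackets is at most $1.1$. Using~\eqref{eq:dense} and $\pi_c\ge9n_c$, we find
\begin{align*}
t\,\E W_c+\pi_c
&\ge2-y_c+\tfrac\kappa3e_c+0.3n_c+\eta^2m_K-1.1\eta^2(m_c+m_v)-O^*(\gamma)\\
&\ge2-y_c+\eta m_c+\eta^2m_K-2\eta^2m_v-O^*(\gamma).
\end{align*}
For sparse $c\in L(v)$, Claim~\ref{cl:sparse} gives $\pi_c\ge2-y_c+\eta m_c$. Sum over $L(v)$, divide by $t$, and apply~\eqref{eq:start} and~\eqref{eq:basic}. The term $\eps=C_1\gamma$ absorbs the error $O^*(\gamma)$, and we obtain $\E W_v+1-u_v\ge1+\eta^2\tm_v$.
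\end{proof}

\subsection*{Choosing an outcome}

We gather all errors at a vertex into one random variable. Define
\begin{align*}
\ell_c&=\frac1t\sum_{c'\in N^*(c)}\frac{U_{v_{c'}}}{u_{v_{c'}}},&
\psi_c&=\min\{1,(\ell_c-e_c-\kappa)^+/\kappa\},\\
S_v&=\frac1t\sum_{\text{sparse }c\in L(v)}X_c,&
Z_v&=\frac1{t^2}\sum_{c\in L(v)}\sum_{c'\in K_c}(1-X_cX_{c'}U_{v_{c'}}).
\end{align*}
Note that $\E\ell_c=e_c$. Call $c$ \emph{overloaded} if $\ell_c\ge e_c+2\kappa$, that is, if $\psi_c=1$. Put
\[
\xi_v=|W_v-\E W_v|+|S_v-\E S_v|+\theta Z_v+\frac1t\sum_{c\in L(v)}(\psi_c+\theta\ell_c).
\]
Vertices can share their errors through the clusters. This is described by the symmetric matrix
\[
P(v,w)=\sum_K\frac{|K\cap L(v)|\,|K\cap L(w)|}{t|K|}.
\]
Its entries are at most $\gamma$, and its row sum at $v$ lies in $[1-m_v,1]$. Let $s$ be as in~\eqref{eq:s}, and let $\cB$ be given by Lemma~\ref{lem:smooth} for the vector $\tm/C_1$.

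Suppose that a vector $\zeta\ge0$ on $V$ satisfies
\begin{equation}\label{eq:tests}
\ip b\zeta\le O(\theta)\ip b\tm+O^*(1)\quad\text{for all }b\in\cB.
\end{equation}
After division by a suitable absolute multiple of $\theta C_1$, it satisfies the hypothesis of Lemma~\ref{lem:smooth}(ii). As $\gamma\ll1/C_1$, we conclude that
\begin{equation}\label{eq:sums}
\zeta(A)\le O(\theta)\tm(A)+\gamma^{1/3}s(A)\quad\text{for all }A\subseteq V.
\end{equation}
In particular, $\zeta_v=O(\theta)$ for every $v$.

\begin{claim}\label{cl:outcome}
There is a set of activated items for which $\xi$ satisfies~\eqref{eq:tests}.
\end{claim}

\begin{proof}
Let $\chi_c(i)$ and $\chi_c'(i)$ indicate that the item $i$ meets $N^+(c)$ and $L(v_c)$, respectively. As functions of the set of accepted items, $W_v$, $S_v$ and $\xi_v$ are $O^*(1)a_v$-Lipschitz, where
\[
a_v=\frac1t\sum_{c\in L(v)}\Bigl(\chi_c+\frac1t\sum_{c'\in K_c}\chi_{c'}+\frac1t\sum_{c'\in N^+(c)}\chi_{c'}'\Bigr).
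\]
An item has at most two colours. The three terms thus contribute at most $2\gamma$, $6\gamma$ and $2\gamma$ to $a_v(i)$, and at most $6$, $7$ and $6$ to $\sum_va_v(i)$. Also $\ip{\chi_c}p=O^*(m_c+m_{K_c})$ and $\ip{\chi_c'}p=O^*(m_{v_c})$. Hence
\[
a_v(i)\le10\gamma,\qquad\sum_va_v(i)\le20,\qquad\ip{a_v}p=O^*(\tm_v).
\]

By Lemma~\ref{lem:local}(a), the variances of $W_v$ and $S_v$ are $O^*(\gamma\tm_v)\le\theta^2\tm_v^2$. In the same way $\Var\ell_c=O^*(\gamma)$, so $\E\psi_c=O^*(\gamma)$ by Chebyshev's inequality. By~\eqref{eq:basic} and~\eqref{eq:kill} we have $\E Z_v=O(\tm_v)$, and $\frac1t\sum_{c\in L(v)}e_c\le3m_v$. Altogether, $\E\xi_v=O(\theta)\tm_v$.

By Lemma~\ref{lem:smooth}(i), the vectors $\frac1{20}\sum_vb_va_v$, $b\in\cB$, form a light family. They are Lipschitz vectors for the functions $\ip b\xi$, once these are divided by a constant $O^*(1)$. Apply Lemma~\ref{lem:local}(b) with an error parameter that is sufficiently small in terms of $h$. We obtain an outcome with $\ip b\xi\le\E\ip b\xi+\theta\ip b\tm+O^*(1)$ for all $b\in\cB$.
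\end{proof}

Fix this outcome. We next colour the saturated vertices that are still uncoloured.

\begin{claim}\label{cl:saturated}
The lists of the uncoloured saturated vertices have an independent transversal $\Phi_1$ of free sparse colours such that $|N(\Phi_1)\cap L(v)|=O(t\zeta_v)$ for all $v\in V$, where $\zeta\ge0$ satisfies~\eqref{eq:tests}.
\end{claim}

\begin{proof}
Let $v$ be uncoloured and saturated. By~\eqref{eq:basic}, it has at least $t/4$ sparse colours, so $\E S_v\ge q_*/4$. Since $\xi_v=O(\theta)$, at least $q_*t/5$ of its sparse colours are free and not overloaded. Spread weight $1$ evenly over them. Doing this for each such $v$ defines $x\in[0,1]^{V(H)}$. For every colour $c$,
\[
x(N(c))\le(10u_*/q_*)\ell_c\le\theta\ell_c.
\]
So $\Delta(x)\le4\theta$ in the graph $H$, and the linear forms $\zeta_v(x)=\frac1t\sum_{c\in L(v)}x(N(c))$ satisfy $\zeta_v(x)\le\xi_v$.

By Lemma~\ref{lem:smooth}(i), the coefficient vectors of the forms $\ip b{\zeta(x)}/3$ are light. Thin $x$ down to a large absolute constant $k_1$, tracking these forms and the forms $x(L(v))$. All nonzero values of the resulting vector $x'$ equal $1/k_1$. We have $x'(L(v))\ge1/2$ for the vertices concerned, $\Delta(x')\le1/10$, and $\ip b{\zeta(x')}\le2\ip b\xi+6$ for $b\in\cB$.

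Within $\supp x'$, the lists have size at least $k_1/2$ and the degrees are at most $k_1/10$. Haxell's theorem~\cite{Hax}, that lists of size $2\Delta$ suffice when the maximum degree is at most $\Delta$, provides $\Phi_1\subseteq\supp x'$. Finally, $|N(\Phi_1)\cap L(v)|\le k_1t\,\zeta_v(x')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase1}]
Let $\Phi$ consist of the used colours together with $\Phi_1$. Let $V'$ be the set of uncoloured vertices that are not saturated. For $v\in V'$, let $L'(v)$ consist of the free dense colours of $L(v)$ that are neither overloaded nor adjacent to $\Phi_1$. Put $\xi'=\xi+\zeta$, which satisfies~\eqref{eq:sums}. Only $O(t\xi_v')$ free dense colours of $L(v)$ are missing from $L'(v)$.

Give each dense colour the \emph{capacity} $\hat w_c=4/(tu_{v_c})$, and put $\gamma'=4\gamma/u_*$. Write $L(A)$ and $L'(A)$ for unions of lists. We show that
\begin{equation}\label{eq:hall}
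\sum_K\min\{1,\hat w(K\cap L'(A))\}\ge(1+\gamma')|A|\quad\text{for all }A\subseteq V'.
\end{equation}
Let $F$ be the set of dense colours with $X_cU_{v_c}=1$. For a cluster $K$, put
\[
\phi_K=\frac{|K\cap F\cap L(A)|}t,\quad
\phi_K'=\frac{|(K\cap F)\setminus L(A)|}t,\quad
w_K=\sum_{c\in K\cap L(A)}\frac{W_c^+}{u_{v_c}}.
\]
Since $W_c^+\le3X_c/t$, we have $\hat w(K\cap F\cap L(A))\ge w_K+\phi_K$. If $\Sigma$ denotes the part of $\Sigma_K$ coming from $L(A)$, then
\[
w_K=\Sigma(2-\Sigma_K)^+\le\Sigma(2-0.9\phi_K'-\Sigma)^+\le(1-0.45\phi_K')^2\le1-\phi_K'/3.
\]
Let $\nu=\sum_K\min\{\phi_K,\phi_K'\}$. These two bounds and Claim~\ref{cl:dense} show that the left side of~\eqref{eq:hall} is at least
\begin{equation}\label{eq:almost}
\sum_{v\in A}\frac{W_v-O(\xi_v')}{u_v}+\frac\nu3
\ge|A|+\sum_{v\in A}\frac{\eta^2\tm_v-O(\xi_v')}{u_v}+\frac\nu3.
\end{equation}

Now $P(A,V\setminus A)$ counts pairs of colours in a common cluster, one in $L(A)$ and one outside it, each with weight at most $2/t^2$. Those not contained in $F$ are counted by $Z(A)$. Hence
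\[
s(A)\le\tm(A)+2\sum_K\phi_K\phi_K'+2Z(A)\le\tm(A)+3\nu+2\xi(A)/\theta.
\]
Substituting~\eqref{eq:sums} and rearranging gives $s(A)=O(\tm(A)+\nu)$. Therefore $\xi'(A)=O(\theta)(\tm(A)+\nu)$. If $u_v<1/2$, then $\tm_v\ge1/20$ by~\eqref{eq:basic}, so $\xi_v'=O(\theta)\tm_v$ for such $v$ individually. It follows that
\[
\sum_{v\in A}\frac{\xi_v'}{u_v}=O(\theta)\Bigl(\sum_{v\in A}\frac{\tm_v}{u_v}+\nu\Bigr).
\]
So~\eqref{eq:almost} is at least $|A|+\eta^2\tm(A)/2\ge(1+\eta^2C_1\gamma/2)|A|$, which proves~\eqref{eq:hall}.

Consider the network in which each $v\in V'$ has supply $1+\gamma'$, each $c\in L'(v)$ is an arc from $v$ to $K_c$ of capacity $\hat w_c$, and each cluster can absorb $1$. By~\eqref{eq:hall} and the max-flow min-cut theorem, there is a flow $x\le\hat w$ satisfying (M1) with $\gamma'\le\alpha$ in place of $\gamma$. Property (M2) holds because $|K\cap L(v)|\le\gamma t$. Finally, no $c\in L'(V')$ is overloaded, so $x(N^*(c))\le4\ell_c\le16\kappa\le\alpha$. This is (M3).
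\end{proof}

\section{The finishing phase}\label{sec:finish}

In this section we prove Theorem~\ref{thm:phase2}. Regard each colour $c$ as an edge of a bipartite multigraph on $U=V(G)\cup\cK$, joining its vertex $v_c$ to its class $K_c$. Let $\Gamma$ be obtained from $H$ by deleting the edges inside the classes. It suffices to find an independent set of $\Gamma$ whose colours, regarded as edges, satisfy Hall's condition for $V(G)$.

We shall sample the colours while preserving all cuts, in the spirit of Karger~\cite{Kar}. Any logarithmic loss would be too much, so we first need an efficient way to count cuts.

Divide the weights $x$ by $1+3\gamma$. For $u,u'\in U$, let $P(u,u')$ be the total weight of the colours joining them. Then $P$ has zero diagonal and entries at most $\gamma$. In the notation of~\eqref{eq:s},
\begin{equation}\label{eq:g}
\gamma\le g_v=\frac{2\gamma}{1+3\gamma}\le\frac23g_K\qquad(v\in V(G),\ K\in\cK).
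\end{equation}
Writing $\partial S$ for the set of colours with exactly one end in $S$, we have $s(S)=x(\partial S)+g(S)$. Every nonempty $S$ has $s(S)\ge1$. This follows from~\eqref{eq:g} if $|S|\ge1/\gamma$, and from $s(S)\ge|S|-\gamma|S|(|S|-1)$ otherwise.

\subsection*{Counting cuts}

A nonempty set $Q\subseteq U$ is an \emph{atom} if
\begin{itemize}
\item $P(S,Q\setminus S)\ge3/8$ whenever $\varnothing\ne S\subsetneq Q$, and
\item $P(u,Q)\le5/8$ whenever $u\notin Q$.
\end{itemize}

\begin{claim}\label{cl:decompose}
For every nonempty $S\subseteq U$, we can write $\one_S=\sum_j\pm\one_{Q_j}$, where the $Q_j$ are atoms and $\sum_js(Q_j)\le4s(S)$.
\end{claim}

\begin{proof}
If $S$ is not an atom, then $\one_S=\one_{S_1}\pm\one_{S_2}$ for nonempty sets with $s(S_1)+s(S_2)<s(S)+3/4$. Indeed, if the first condition fails, take the corresponding partition of $S$. If the second fails at $u$, take $S\cup\{u\}$ and $\{u\}$. In both cases $s(S_1),s(S_2)<s(S)$. Induction on $s(S)$ now gives a decomposition with $\sum_j(s(Q_j)-3/4)\le s(S)-3/4$. The claim follows because $s(Q_j)\ge1$.
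\end{proof}

The next proof uses an idea of Ghaffari, Nowicki and Thorup~\cite{GNT}: choosing two random edges at each vertex leaves few components.

\begin{claim}\label{cl:count}
For each $u_0\in U$, we have $\sum_{Q\ni u_0}e^{-160s(Q)}\le2$, where the sum is over atoms.
\end{claim}

\begin{proof}
Form a random graph on $U$ as follows. Each $u$ makes two independent \emph{picks}. A pick is $u'$ with probability $P(u,u')$ and is blank with probability $g_u$. Join $u$ to its picks. In addition, give each pair $uu'$ an independent exponential clock of rate $P(u,u')$, and add the pair if its clock rings by time $1$. It suffices to show that each atom $Q$ with $|Q|\ge2$ is a component with probability at least $e^{-160s(Q)}$, since these events are disjoint for $Q\ni u_0$.

Every vertex sends weight at most $5/8$ across the cut defined by $Q$. So no pick or added pair crosses the cut with probability at least $e^{-8x(\partial Q)}e^{-x(\partial Q)}\ge e^{-9s(Q)}$. Condition on this event. The picks remain independent, and their probabilities grow by a factor of at most $3$.

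Let $N$ be the number of components that the picks form on $Q$. At most $24\gamma|Q|$ components have more than $1/(24\gamma)$ vertices. The expected number of blank picks in $Q$ is at most $6g(Q)$. Suppose that $u$ lies in a component that is neither large nor contains a blank pick. Following picks from $u$ then reaches exactly $n$ vertices, including $u$, for some $n\le1/(24\gamma)$. If we expose their picks in breadth-first order, then $n+1$ of the first $2n$ land among the at most $n$ vertices already found. This has probability at most $4^n(3\gamma n)^{n+1}\le3\gamma n2^{-n}$, and the sum over $n$ is at most $6\gamma$. Thus
\[
\E N\le30\gamma|Q|+6g(Q)\le36s(Q),
\]
and $N\le72s(Q)$ with probability at least $1/2$.

Now run the clocks. While $Q$ has $i\ge2$ components, the pairs joining different components have total rate at least $3i/16$, because $Q$ is an atom. The time needed to connect $Q$ is therefore stochastically at most the maximum of $N$ independent exponential variables of rate $3/16$. So it is at most $1$ with probability at least $(1-e^{-3/16})^N\ge e^{-2N}$. In total, $Q$ is a component with probability at least $\frac12e^{-153s(Q)}\ge e^{-160s(Q)}$.
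\end{proof}

A \emph{form} is a nonempty multiset $\cQ$ of signed atoms whose \emph{size} $\|\cQ\|=\sum_{Q\in\cQ}s(Q)$ is at most $4|U|$. Let $f_\cQ$ be the corresponding signed sum of indicators, and put
\[
\out\cQ=\{c:f_\cQ(v_c)-f_\cQ(K_c)=1\}.
\]
Given weights $x'$, join two members of $\cQ$ if their boundaries share a colour of $\supp x'$. This splits $\cQ$ into \emph{$x'$-connected} components. Within $\supp x'$, the set $\out\cQ$ is the disjoint union of the corresponding sets for the components.

Call $x'$ \emph{faithful} if $|x'(\out\cQ)-x(\out\cQ)|\le\|\cQ\|/50$ for every form. Applying this to $\{+Q\}$ and $\{-Q\}$ shows that $x'(\partial Q)\le2s(Q)$ for every atom. Hence $x'(\out\cQ)\le2\|\cQ\|$ for every form.

\begin{claim}\label{cl:forms}
Let $k$ be sufficiently large, let $x'$ be faithful and $2k$-coarse, and let $c\in\supp x'$. Then $\sum k^{-3\|\cQ\|}\le1/k$, where the sum is over the $x'$-connected forms with $c\in\out\cQ$.
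\end{claim}

\begin{proof}
Consider rooted trees labelled by signed atoms, in which the boundaries of adjacent labels share a colour of $\supp x'$. The weight of a tree is the product of $k^{-3s(Q)}$ over its labels. Let $Z_n$ be the maximum, over $c\in\supp x'$, of the total weight of the trees of height less than $n$ whose root has $c$ in its boundary. Every connected form has a spanning tree, so it suffices to show that $Z_n\le1/k$ for all $n$.

We have $Z_0=0$. The boundary of an atom $Q$ contains at most $4ks(Q)$ colours of $\supp x'$. So the subtrees below a root labelled $Q$ form a multiset drawn from a family of total weight at most $4ks(Q)Z_n$. These multisets have total weight at most $\exp(8ks(Q)Z_n)$. If $Z_n\le1/k$, then Claim~\ref{cl:count}, applied at both ends of $c$, gives
\[
Z_{n+1}\le\max_c\ 2\sum_{Q:\,c\in\partial Q}(e^8/k^3)^{s(Q)}\le8e^{168}/k^3\le1/k.\qedhere
\]
\end{proof}

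\subsection*{Sampling the colours}

As in the work of Bilu and Linial~\cite{BL}, it is enough to impose bad events on connected objects.

\begin{proof}[Proof of Theorem~\ref{thm:phase2}]
Let $k_1$ be a sufficiently large absolute constant, and put $\alpha=1/k_1$. Thin $x$ down to $k_1$ in the graph $\Gamma$. At each step, apply Lemma~\ref{lem:thin} with $D=1$ to the weights of the sets $\out\cQ$, where $\cQ$ ranges over the forms that are connected for the current vector. We take $m_\cQ=2\|\cQ\|$. As long as the current vector is faithful, Claim~\ref{cl:forms} verifies the hypothesis of the lemma. Summing over components, one step changes the weight of $\out\cQ$ by at most $4k^{-1/5}\|\cQ\|$ for \emph{every} form. Since $32k_1^{-1/5}\le1/50$, faithfulness persists.

Write $k=k_1$, and let $x'$ be the final vector. By (M2), all initial weights were at most $1/k$, so all nonzero values of $x'$ equal $1/k$. By (M3), $\Delta(x')\le\alpha+16k^{-1/5}\le k^{-1/6}$. Thus $\Gamma[\supp x']$ has maximum degree at most $k^{5/6}$.

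Select each colour of $\supp x'$ independently with probability $p=k^{-9/10}$. We wish to avoid two kinds of event:
\begin{itemize}
\item both ends of an edge of $\Gamma$ are selected;
\item no colour of $\out\cQ$ is selected, where $\cQ$ is an $x'$-connected form with $x'(\out\cQ)\ge\|\cQ\|/50$.
\end{itemize}
Take $\tau=p/4$ in the Local Lemma. An event of the second kind involves $N\ge k\|\cQ\|/50$ variables, and contributes at most $e^{-pN/2}\le k^{-3\|\cQ\|}$. By Claim~\ref{cl:forms}, the sum at any one variable is at most $k^{5/6}p^2e^p+1/k\le\tau$. So there is a selection that avoids all these events. In particular, it is independent in $\Gamma$.

Suppose that the selected colours contain no matching covering $V(G)$. By Hall's theorem, there are $A\subseteq V(G)$ and $B\subseteq\cK$ with $|A|=|B|+1$ such that no selected colour joins $A$ to $\cK\setminus B$. Let $S=A\cup B$, and put $x^{\mathrm{out}}=P(A,\cK\setminus B)$ and $x^{\mathrm{in}}=P(V(G)\setminus A,B)$. By~\eqref{eq:g}, $g(A)\le\frac23g(B)+2\gamma$. Therefore
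\[
x^{\mathrm{out}}-x^{\mathrm{in}}=1-g(A)+g(B)\ge\tfrac12+\tfrac13g(B),
\]
and so $s(S)=x^{\mathrm{out}}+x^{\mathrm{in}}+g(A)+g(B)\le6x^{\mathrm{out}}$.

Claim~\ref{cl:decompose} gives a form $\cQ$ with $f_\cQ=\one_S$ and $\|\cQ\|\le4s(S)$. The set $\out\cQ$ consists precisely of the colours joining $A$ to $\cK\setminus B$. Hence $x(\out\cQ)\ge\|\cQ\|/24$, and by faithfulness $x'(\out\cQ)\ge\|\cQ\|/50$. Some component of $\cQ$ satisfies the same inequality. So a colour of $\out\cQ$ was selected, a contradiction.

The resulting matching is an independent transversal of $H$ with at most one colour in each class.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have not determined the best constant in Theorem~\ref{thm:main}, and our proof gives a very large one. By Proposition~\ref{prop:lower}, it is at least $2$. The most attractive remaining question is whether the example of Bohman and Holzman is extremal: is $\Lambda_\ell(d)=\Lambda(d,1)=d+2$ for all large $d$? More generally, is $\Lambda(d,\mu)\le d+2\mu$ when $d$ is large in terms of $\mu$? The construction in the appendix embeds the extremal examples for Haxell's theorem in covers of small multiplicity. This suggests that an exact answer will need her argument as well as probabilistic ones.

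Kang and Kelly proposed in the arXiv version of~\cite{KK} that~\eqref{eq:KK} should persist if multiplicity is also averaged over each list. This is restated as a problem in~\cite{GKTW}. We observe that the forests constructed in Section~2 of that paper already give a negative answer. They have lists of size $t$, average colour degree at most $(1/4+o(1))t$, and no independent transversal. Yet the edges between any two lists form a single star, so the average multiplicity is at most $1$. Thus the multiplicity hypothesis in Theorem~\ref{thm:main} cannot be averaged. These forests have maximum degree $t$, so they do not bear on the conjecture of Loh and Sudakov~\cite{LS} for covers with maximum degree $d$ and $o(d^2)$ edges between any two lists. We do not settle that conjecture here.

\appendix
\section{Proof of Proposition~\ref{prop:lower}}

Szab\'o and Tardos~\cite{ST} constructed a disjoint union of copies of $K_{d,d}$, partitioned into parts of size $2d-1$, with no independent transversal. We split its parts into lists by the method of~\cite{HW}.

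Let $r=\lfloor d/\mu\rfloor+1\ge2$, and let $k\ge0$ be an integer with $rk\le2d-1$. Shrink each part to $rk$ vertices. Order these so that vertices from the same side of the same $K_{d,d}$ are consecutive, and deal them cyclically into $r$ lists. Each side then has at most $\lceil d/r\rceil\le\mu$ vertices in any list. Discard any edges inside a list.

For each original part, add $r-1$ new complete $r$-partite graphs with classes of size $\mu$, and put the $i$th class of each into the $i$th list of that part. The resulting cover has maximum degree at most $d$, multiplicity at most $\mu$, and lists of size $(r-1)\mu+k$.

An independent transversal contains at most one colour from each new $r$-partite graph. It would therefore contain an original vertex from every original part, which is impossible. Hence $\Lambda(d,\mu)>(r-1)\mu+k$.

For the first assertion, take $k=d-(r-2)\mu-1$. This is permitted since $2d-r(k+1)=(r-2)(r\mu-d)\ge0$. For the second, take $k=2\mu-1$. Here $(r-1)\mu=d$ and $rk=2d-d/\mu+2\mu-1\le2d-1$. \qed

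\end{document}
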